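\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{fact}[theorem]{Fact}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\mathsf{Supp}}

\begin{document}
\title{Deterministic Welfare Maximization Requires Polynomial Interaction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how many rounds of communication a market of $n$ unit-demand bidders needs in order to reach an approximately efficient allocation. Alon, Nisan, Raz and Weinstein (FOCS'15) proved that $r$ rounds of low bandwidth cannot beat the ratio $\Omega(n^{1/5^{r+1}})$. The resulting round lower bound for constant approximation was later raised to $\Omega(\log n/\log\log n)$, which is tight for randomized protocols.

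We find the tradeoff for deterministic protocols. If each bidder writes $\ell$ arbitrary bits in each of $r$ rounds, then the approximation ratio is $\Omega(n/(\ell r^2))$, even for estimating the optimal welfare. We also give a protocol that meets this bound. For fixed $\eps>0$, all $\alpha\ge1+\eps$ and all $\ell\ge\log n$ with $\alpha\ell\le n/\log^6n$, an $\alpha$-approximation takes $\Theta(\sqrt{n/(\alpha\ell)})$ rounds. The lower bound answers a question of Nisan (SODA'21) and proves the deterministic case of the conjecture that exact matching needs polynomially many rounds.
\end{abstract}

\section{Introduction}

Consider a market with $n$ bidders and $n$ items, in which every bidder privately holds the set of items that she would accept. In each round all bidders simultaneously write up to $\ell$ bits on a public blackboard. After $r$ rounds a referee reads the board and outputs a matching. We ask how close this matching can be to a maximum one.

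The question is due to Dobzinski, Nisan and Oren \cite{DNO14}, whose randomized protocols with $\ell=O(\log n)$ achieve ratio $O(n^{1/(r+1)})$ in $r$ rounds and ratio $1+\eps$ in $O(\eps^{-2}\log n)$ rounds. Alon, Nisan, Raz and Weinstein \cite{ANRW15} gave the first lower bound for several rounds: with bandwidth $n^{1/5^{r+1}}$ the ratio is $\Omega(n^{1/5^{r+1}})$. Thus a constant ratio at polylogarithmic bandwidth takes $\Omega(\log\log n)$ rounds. Braverman and Oshman \cite{BO17} improved this to $\Omega(\log n/\log\log n)$, and Mehra, Mukhopadhyay and Shah \cite{MMS26} showed that a randomized protocol reaches a constant ratio in that many rounds.

These lower bounds fix an input distribution, so they cannot separate deterministic protocols from randomized ones. For one deterministic round, \cite{DNO14} proved the much stronger bound $n/(8\ell+4\log n)$. For two or more rounds, to our knowledge, nothing beyond the randomized bounds was known. Nisan \cite[Open Problem 3]{Nis21} asked whether a deterministic protocol with few rounds and short messages might even find a perfect matching. We show that it cannot, and we determine the number of rounds needed for approximation.

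\medskip\noindent
{\bf Theorem:} For all $r,\ell\ge1$, every deterministic $r$-round protocol with bandwidth $\ell$ has approximation ratio $\Omega(n/(\ell r^2))$. Conversely, for fixed $\eps>0$, every $\alpha\ge1+\eps$ and every $\ell\ge\log n$, some deterministic protocol with bandwidth $\ell$ achieves ratio $\alpha$ in $O(\sqrt{n/(\alpha\ell)}+\log^3n)$ rounds.
\medskip

In particular, at logarithmic bandwidth a deterministic market needs $\Theta(\sqrt{n/\log n})$ rounds to reach any fixed ratio above $1$. With $n^{o(1)}$ rounds and bandwidth $n^{o(1)}$ its ratio is $n^{1-o(1)}$. The lower bound also applies to estimating the welfare and to deciding whether a perfect matching exists. It concerns deterministic protocols only, and the protocols quoted above show that it fails for randomized ones.

\paragraph{Our Techniques.}
Our adversary draws a small random set of items in each round, and lets all bidders answer as if they demanded only items drawn so far. This plan comes from the one-round argument of \cite{DNO14} and the query adversary of \cite{Nis21}. The difficulty with arbitrary messages is to continue. Once the protocol has seen one random set, each bidder must move her demand to the next one, while staying consistent with everything she has written.

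We describe a bidder's remaining inputs by a sequential rejection sampler. At every coordinate it is offered a random item, which it either accepts or replaces by an old item. After a message we build a new sampler that produces only inputs with that message. Wherever the message makes an item too likely to be obtained from a new offer, the new sampler takes it from the previous offer. We show that the resulting damage to the acceptance probabilities is at most a constant times the entropy of the message. The damage therefore adds up over the rounds, and the instance needs no recursion.

Keeping inputs well spread outside a small structured part is in the spirit of lifting theorems \cite{GPW17}. Finding a member of a spread family inside a random set is the subject of \cite{ALWZ21}. The lemma proved there loses logarithmic factors, which we avoid by always having an old item to fall back on. The use of Hellinger distance to bound information follows \cite{BJKS04}.

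\subsection{More context and related models}

The closest earlier results concern \emph{demand queries}, in which a bidder only reports her first acceptable item in a given order. Nisan \cite{Nis21} proved a polynomial round lower bound for deterministic algorithms of this kind, and posed its extension to communication protocols as a challenge. For $q$ queries per round with $rq\ge n$, \cite{MMS26} placed the best deterministic ratio between $\Omega(n^2/(r^2q\log(2+rq/n)))$ and $O(n^2\log^2n/(r^2q))$. So the shape of our tradeoff, and an algorithm attaining it up to logarithmic factors, were known for queries. Our contributions are the lower bound for unrestricted messages and the removal of the logarithmic factors, in the communication model, from both sides.

A different model lets the items speak as well, so that every edge is seen by two players. Round lower bounds for that model appear in \cite{AKZ22}. Our results do not apply to it.

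\subsection{Open problems}

It was conjectured in \cite{ANRW15} that exact matching with bandwidth $n^{o(1)}$ takes $n^{\Omega(1)}$ rounds. We prove this for deterministic protocols, and the randomized case remains open. We also do not know whether our bound $\Omega(\sqrt{n/\ell})$ is tight for exact matching. Finally, our protocol is not explicit, and it matches the lower bound only up to polylogarithmic factors when $r$ is below a power of $\log n$ or $\ell$ is below $\log n$.

\section{Preliminaries}

Logarithms are in base $2$, and all random variables have finite support. For a sequence $X$ we write $X_{<i}=(X_1,\dots,X_{i-1})$, and similarly $X_{\le i}$, $X_{\ge i}$ and $X_{>i}$. We write $X\sim X'$ for equality in distribution. For a function $f$ on $[d]$, both $\bar f$ and $\E_vf(v)$ denote its uniform average. We put $t_+=\max(t,0)$.

\subsection{Communication Model}

The input is a bipartite graph $G$ on $n$ bidders and $n$ items, and $\nu(G)$ is the size of its maximum matching. Each bidder knows her own neighborhood, called her \emph{demand set}. In a deterministic protocol her message is a function of this set and of the board at the start of the round. The \emph{bandwidth} is the maximum length of a message, and the \emph{transcript} is the final content of the board.

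The referee's matching $\hat M$ is a function of the transcript. As in \cite{ANRW15}, it may contain non-edges, which earn nothing. A protocol has \emph{approximation ratio} $\alpha\ge1$ if $|\hat M\cap E(G)|\ge\nu(G)/\alpha$ for every $G$. It \emph{estimates the welfare within $\alpha$} if it always outputs a number in $[\nu(G)/\alpha,\nu(G)]$.

Our lower bound allows bits to be spent unevenly. A protocol has \emph{cost} $C$ if, given the board, the possible messages of each bidder form a prefix-free set, and at most $C$ bits are written in total on every input. An $r$-round protocol with bandwidth $\ell\ge1$ can be encoded with messages of length exactly $\ell+1$, and then has cost $2n\ell r$.

\subsection{Information theory}

We use the chain rule for mutual information, and the inequality $H(M)\le\E|M|$ for a random word $M$ from a prefix-free set \cite{CT06}. For distributions $P,Q$ let
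\[
h^2(P,Q)=\sum_a\bigl(\sqrt{P(a)}-\sqrt{Q(a)}\bigr)^2 .
\]
The following properties are standard.

\begin{fact}\label{f:hel}
The function $h^2$ is convex in each argument and satisfies $h^2(P,Q)\le2h^2(P,R)+2h^2(R,Q)$. It is at most the Kullback--Leibler divergence $\mathbb D(P\|Q)$.
\end{fact}

We measure how far a probability has dropped below $1/3$ by the nonincreasing convex function
\[
\varphi(t)=\bigl((1/3-t)_+\bigr)^2\qquad(t\ge0).
\]

\begin{fact}\label{f:phi}
If $Z\ge0$ is a random variable with mean $x\le1/2$, then
\[
\E\varphi(Z)\le\varphi(x)+\mathrm{Var}(Z)
\qquad\text{and}\qquad
\E\varphi(Z)\le\varphi(x)+4\,\E\bigl(\sqrt Z-\sqrt x\bigr)^2 .
\]
\end{fact}

\begin{proof}
Let $B(y)=\varphi(y)-\varphi(x)-\varphi'(x)(y-x)$, so that $\E B(Z)=\E\varphi(Z)-\varphi(x)$. The derivative $\varphi'$ is $2$-Lipschitz, so $B(y)\le(y-x)^2$. This gives the first bound. For $y\le1$ it also gives $B(y)\le2(x+y)(\sqrt y-\sqrt x)^2\le3(\sqrt y-\sqrt x)^2$. For $y>1$ we have $y>2x$, and hence $\sqrt y+\sqrt x\le6(\sqrt y-\sqrt x)$. Since $\varphi'$ takes values in $[-2/3,0]$, in this case $B(y)\le\frac23(y-x)\le4(\sqrt y-\sqrt x)^2$.
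\end{proof}

\section{Hard inputs for deterministic protocols}\label{s:hard}

Fix an integer $1\le s\le n$ and let $d=\lfloor n/s\rfloor$. We identify $sd$ of the items with $[s]\times[d]$, and nobody will demand the others. Every demand set will have the form
\[
S(x)=\{(i,x_i):i\in[s]\},\qquad x\in[d]^s .
\]
The adversary keeps a set $T\subseteq[s]\times[d]$ of \emph{old} items. We write $T_i=\{v:(i,v)\in T\}$, and these sets will always be nonempty.

\begin{definition}[Admissible functions]
A function $\lambda:[d]\to[0,1]$ is \emph{admissible} if $\lambda(v)\le(1-\bar\lambda)/2$ for all $v$. Its \emph{loss} is $\Phi(\lambda)=\E_v\varphi(\lambda(v))$.
\end{definition}

An admissible function has $\lambda(v)\le1/2$ for all $v$, and averaging the condition gives $\bar\lambda\le1/3$.

\begin{definition}[Samplers]\label{d:sampler}
A \emph{$T$-sampler} $\sigma$ assigns to every $i\in[s]$ and every prefix $z\in[d]^{i-1}$ an admissible function $\lambda_z$ and a distribution $\tau_z$ on $T_i$. To \emph{run} $\sigma$, draw a uniform \emph{offer} $W\in[d]^s$, and for $i=1,\dots,s$ do the following with fresh coins, where $z=X_{<i}$.
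\begin{itemize}
\item With probability $\lambda_z(W_i)$, set $Y_i=X_i=W_i$.
\item Otherwise, set $Y_i=\bot$ and draw $X_i$ from $\tau_z$.
\end{itemize}
We write $\supp(\sigma)$ for the support of $X$. The \emph{loss} of $\sigma$ is $\Phi(\sigma)=\sum_{i=1}^s\E\,\Phi(\lambda_{X_{<i}})$.
\end{definition}

Averaging over the offer, the law of $X$ is given by
\begin{equation}\label{e:law}
\Pr[X_i=v\mid X_{<i}=z]=\lambda_z(v)/d+(1-\bar\lambda_z)\,\tau_z(v).
\end{equation}
A bidder described by a sampler of small loss might demand only old items, but she might also demand almost any given item.

\begin{fact}\label{f:two}
Let $\sigma$ be a $T$-sampler.
\begin{enumerate}[(i)]
\item Some $x\in\supp(\sigma)$ has $S(x)\subseteq T$.
\item At most $9d\,\Phi(\sigma)$ items of $[s]\times[d]$ lie outside $\bigcup_{x\in\supp(\sigma)}S(x)$.
\end{enumerate}
\end{fact}

\begin{proof}
With positive probability every $Y_i$ equals $\bot$, which proves (i). If $(i,v)$ lies outside the union, then \eqref{e:law} shows that $\lambda_z(v)=0$ for every $z$ in the support of $X_{<i}$. Each such item contributes $\varphi(0)/d=1/(9d)$ to $\Phi(\sigma)$.
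\end{proof}

\section{The lower bound}

\begin{theorem}[Main Result]\label{t:main}
Let $\pi$ be a deterministic $r$-round protocol with bandwidth $\ell$, where $r,\ell\ge1$. If $\pi$ has approximation ratio $\alpha$, or estimates the welfare within $\alpha$, then
\[
\alpha\ge\frac{n}{20000\,\ell r^2}.
\]
If $\pi$ decides whether $G$ has a perfect matching, or outputs one whenever one exists, then $r=\Omega(\sqrt{n/\ell})$.
\end{theorem}

The adversary will hold one sampler for each bidder. In every round it runs all of them on a common offer, writes the resulting messages, and declares the $s$ offered items old. We will show that a bidder's sampler can be made consistent with her message at an expected loss of $O(\ell)$. If $s$ is a large multiple of $\ell r$, then the final loss is a small fraction of $s$, while only $O(\ell r^2)$ items are old. Fact \ref{f:two} then supplies two graphs with the same transcript and very different welfare.

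We begin with one coordinate. Conditioning on an observation $A$ changes the law of $Y$, and the new law need not be admissible. We cut off the excess probability and generate that part by keeping the offer $W$. This is possible because $W$ is already correlated with $A$.

\begin{lemma}[One coordinate]\label{l:local}
Let $\lambda$ be admissible and let $W$ be uniform in $[d]$. Let $Y=W$ with probability $\lambda(W)$, and $Y=\bot$ otherwise. Let $A$ be independent of $W$ given $Y$. Then for every $(a,w)$ in the support of $(A,W)$ there are an admissible function $\lambda'_{a,w}$ and a number $0\le\kappa_{a,w}\le1-\bar\lambda'_{a,w}$ with the following properties.
\begin{enumerate}[(i)]
\item Given $(A,W)=(a,w)$, let $Y'$ take each value $v\in[d]$ with probability $\lambda'_{a,w}(v)/d+\kappa_{a,w}\mathbf 1[v=w]$, and the value $\bot$ otherwise. Then $(A,Y')\sim(A,Y)$.
\item $\E\,\Phi(\lambda'_{A,W})\le\Phi(\lambda)+30\,I(A;Y\mid W)$.
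\end{enumerate}
\end{lemma}

\begin{proof}
Let $p=1-\bar\lambda=\Pr[Y=\bot]$. Let $Q$ be the law of $A$, and let $Q_y$ be its law given $Y=y$. If $\lambda(v)=0$, put $Q_v=Q_\bot$. The law of $A$ given $W=w$ is
\[
R_w=\lambda(w)Q_w+(1-\lambda(w))Q_\bot .
\]

\paragraph{Proof of (i).}
For $a$ in the support of $A$, define
\[
\beta_a(v)=\frac{\lambda(v)Q_v(a)}{Q(a)},\qquad
p_a=\frac{p\,Q_\bot(a)}{Q(a)},\qquad
\gamma_a(v)=\min\{\beta_a(v),p_a/2\},\qquad
\theta_a=p_a+\bar\gamma_a .
\]
Given $A=a$, the variable $Y$ equals $v$ with probability $\beta_a(v)/d$ and equals $\bot$ with probability $p_a$. In particular $p_a+\bar\beta_a=1$. When $R_w(a)>0$, set
\[
\kappa_{a,w}=\frac{\bigl(\lambda(w)Q_w(a)-p\,Q_\bot(a)/2\bigr)_+}{R_w(a)}\in[0,1],
\qquad
\lambda'_{a,w}=(1-\kappa_{a,w})\,\frac{\gamma_a}{\theta_a},
\]
where $\gamma_a/\theta_a$ is read as $0$ if $\theta_a=0$. When $R_w(a)=0$ we have $\beta_a(w)=0$, and we put $\kappa_{a,w}=0$.

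If $\theta_a>0$, then $\gamma_a/\theta_a$ is bounded by $p_a/(2\theta_a)=(1-\bar\gamma_a/\theta_a)/2$, so it is admissible. Scaling down preserves admissibility. Hence $\lambda'_{a,w}$ is admissible in all cases, and $\bar\lambda'_{a,w}\le1-\kappa_{a,w}$.

By Bayes' rule $\Pr[W=w\mid A=a]=R_w(a)/(d\,Q(a))$, and therefore
\begin{equation}\label{e:keep}
\Pr[W=w\mid A=a]\cdot\kappa_{a,w}=\frac{\beta_a(w)-\gamma_a(w)}{d}.
\end{equation}
Summing over $w$ gives $\E[\kappa_{A,W}\mid A=a]=1-\theta_a$, so
\begin{equation}\label{e:mean}
\E[\lambda'_{A,W}(v)\mid A=a]=\gamma_a(v).
\end{equation}
By \eqref{e:keep} and \eqref{e:mean}, $\Pr[Y'=v\mid A=a]=\beta_a(v)/d$ for every $v\in[d]$. This proves (i).

\paragraph{Proof of (ii).}
We bound all error terms by
\[
\eta=\E_v\bigl[\lambda(v)\,h^2(Q_v,Q_\bot)\bigr].
\]
Since $\lambda(w)\le1-\lambda(w)$, Fact \ref{f:hel} gives
\[
I(A;Y\mid W=w)=\lambda(w)\,\mathbb D(Q_w\|R_w)+(1-\lambda(w))\,\mathbb D(Q_\bot\|R_w)
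\ge\tfrac12\lambda(w)\,h^2(Q_w,Q_\bot).
\]
Thus $\eta\le2I(A;Y\mid W)$, and it suffices to show that the expected loss grows by at most $15\eta$.

First we remove the dependence on $W$. Admissibility says that $p/2\ge\lambda(w)$, so the numerator of $\kappa_{a,w}$ is at most $\lambda(w)|Q_w(a)-Q_\bot(a)|$. Its denominator is at least $\lambda(w)(Q_w(a)+Q_\bot(a))$. Omitting terms with a zero denominator, we get
\[
\E\,\kappa_{A,W}^2=\E_w\sum_aR_w(a)\,\kappa_{a,w}^2
\le\E_w\Bigl[\lambda(w)\sum_a\frac{(Q_w(a)-Q_\bot(a))^2}{Q_w(a)+Q_\bot(a)}\Bigr]\le2\eta .
\]
Since $\gamma_a(v)/\theta_a\le1/2$, the variance of $\lambda'_{A,W}(v)$ given $A=a$ is at most $\frac14\E[\kappa_{A,W}^2\mid A=a]$. By \eqref{e:mean}, the first bound of Fact \ref{f:phi} and the definition of $\gamma_a$,
\begin{equation}\label{e:split}
\E\,\varphi(\lambda'_{A,W}(v))\le\E\,\varphi(\gamma_A(v))+\frac\eta2
\le\E\,\varphi(\beta_A(v))+\E\,\varphi(p_A/2)+\frac\eta2 .
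\end{equation}

The variable $\beta_A(v)$ has mean $\lambda(v)\le1/2$. The variable $p_A/2$ has mean $p/2\in[1/3,1/2]$, where $\varphi$ vanishes. The second bound of Fact \ref{f:phi} therefore gives
\begin{equation}\label{e:terms}
\E\,\varphi(\beta_A(v))\le\varphi(\lambda(v))+4\lambda(v)\,h^2(Q_v,Q),
\qquad
\E\,\varphi(p_A/2)\le2p\,h^2(Q_\bot,Q).
\end{equation}
We have $Q=\E_v[\lambda(v)Q_v]+p\,Q_\bot$, so $h^2(Q_\bot,Q)\le\eta$ by convexity. By Fact \ref{f:hel} again,
\[
\E_v\bigl[\lambda(v)\,h^2(Q_v,Q)\bigr]\le2\eta+2\bar\lambda\eta\le3\eta .
\]
Substituting \eqref{e:terms} into \eqref{e:split} and averaging over $v$, we conclude that
\[
\E\,\Phi(\lambda'_{A,W})\le\Phi(\lambda)+12\eta+2\eta+\eta/2\le\Phi(\lambda)+15\eta .\qedhere
\]
\end{proof}

We next apply this lemma to the coordinates in order. The observation at coordinate $i$ consists of the message together with the \emph{later} coordinates of the offer. This choice preserves the correlation that the later coordinates need, and it makes the information terms telescope.

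\begin{lemma}[One message]\label{l:round}
Run a $T$-sampler $\sigma$ to obtain $W$ and $X$, and let $M=f(X)$ for an arbitrary function $f$. For every $(m,w)$ in the support of $(M,W)$ there is a $(T\cup S(w))$-sampler $\sigma^{m,w}$ such that
\[
\supp(\sigma^{m,w})\subseteq\supp(\sigma)\cap f^{-1}(m)
\qquad\text{and}\qquad
\E\,\Phi(\sigma^{M,W})\le\Phi(\sigma)+30\,H(M).
\]
\end{lemma}

\begin{proof}
Let $A_i=(M,W_{>i})$, and condition on $X_{<i}=z$ for a prefix $z$ of positive probability. Then $W_i$ is uniform. Moreover $A_i$ is independent of $W_i$ given $Y_i$, because the run never reads $W_i$ after choosing $Y_i$. So Lemma \ref{l:local} applies to $\lambda_z,W_i,Y_i,A_i$.

We define $\sigma^{m,w}$ at the prefix $z$. Let $a=(m,w_{>i})$, and let $\lambda'$ and $\kappa$ be the function and number that the lemma attaches to $(a,w_i)$. Let $\rho$ be the law of $X_i$ given $X_{<i}=z$, $A_i=a$ and $Y_i=\bot$. The new sampler uses $\lambda'$ and
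\[
\tau'=\frac{\kappa\,\delta_{w_i}+(1-\kappa-\bar\lambda')\,\rho}{1-\bar\lambda'},
\]
where $\delta_{w_i}$ is the point mass at $w_i$. If the event defining $\rho$ has probability zero, then the coefficient of $\rho$ vanishes by Lemma \ref{l:local}(i). Thus $\tau'$ is a distribution on $T_i\cup\{w_i\}$. If $(z,m,w_{\ge i})$ is outside the support of $(X_{<i},M,W_{\ge i})$, we keep $\lambda_z$ and $\tau_z$. In every case the rule at $z$ depends on $(m,w)$ only through $(m,w_{\ge i})$. We denote its admissible function by $\lambda'_{z,m,w_{\ge i}}$.

Given $(M,W)$, let $X'$ be the result of running $\sigma^{M,W}$ with a new offer and new coins. We claim that
\begin{equation}\label{e:same}
(X'_{<i},M,W_{\ge i})\sim(X_{<i},M,W_{\ge i})\qquad\text{for }i=1,\dots,s+1 .
\end{equation}
This is trivial for $i=1$. Suppose that it holds for $i$. Then $(A_i,W_i)$ has the same law given $X'_{<i}=z$ as given $X_{<i}=z$. By \eqref{e:law}, the coordinate $X'_i$ can be generated by drawing $Y'$ as in Lemma \ref{l:local}(i), and replacing $\bot$ by a sample from $\rho$. The coordinate $X_i$ is obtained from $Y_i$ in the same way, given the prefix and $A_i$. Lemma \ref{l:local}(i) now gives $(X'_{\le i},A_i)\sim(X_{\le i},A_i)$, which is \eqref{e:same} for $i+1$.

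For $i=s+1$ the claim says that $(X',M)\sim(X,M)$. Hence $X'\in\supp(\sigma)$ and $f(X')=M$ with probability one. This proves the statement about supports.

By \eqref{e:same} and Lemma \ref{l:local}(ii),
\[
\E\,\Phi(\sigma^{M,W})=\sum_{i=1}^s\E\,\Phi(\lambda'_{X_{<i},M,W_{\ge i}})
\le\Phi(\sigma)+30\sum_{i=1}^sI(A_i;Y_i\mid X_{<i},W_i).
\]
The suffix $W_{>i}$ is independent of $(X_{<i},W_i,Y_i)$, and $M$ is independent of $(W_i,Y_i)$ given $(X_{\le i},W_{>i})$. Therefore
\begin{align*}
I(A_i;Y_i\mid X_{<i},W_i)&=I(M;Y_i\mid X_{<i},W_{\ge i})\\
&\le I(M;X_i,Y_i\mid X_{<i},W_{\ge i})\\
&=H(M\mid X_{<i},W_{\ge i})-H(M\mid X_{\le i},W_{>i}).
\end{align*}
These differences sum to $H(M\mid W)-H(M\mid X)\le H(M)$.
\end{proof}

Theorem \ref{t:main} will be a consequence of the following statement, which makes no assumption about what the protocol computes.

\begin{theorem}\label{t:fool}
For every deterministic $r$-round protocol of cost $C$ and every integer $1\le s\le n$, there are graphs $G^-$ and $G^+$ with the same transcript such that
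\[
\nu(G^-)\le(r+1)s\qquad\text{and}\qquad\nu(G^+)\ge n-s-\frac{270\,C}{s}.
\]
\end{theorem}

\begin{proof}
We describe a random process that maintains a board, a set $T$, and a $T$-sampler $\sigma_u$ for every bidder $u$. Its invariant is that the protocol produces the current board whenever each $u$ has a demand set $S(x^u)$ with $x^u\in\supp(\sigma_u)$.

At the start the board is empty and $T=[s]\times\{1\}$. Every sampler has $\lambda_z\equiv1/3$ and $\tau_z=\delta_1$ for all $z$. The constant function $1/3$ is admissible and has zero loss.

In a given round, the board determines for each bidder $u$ the message $f_u(x)$ that she writes on the demand set $S(x)$. Draw one uniform offer $W$, independently of the past. Run every $\sigma_u$ on this offer to obtain $X^u$, and write $M_u=f_u(X^u)$ on the board. Then replace $T$ by $T\cup S(W)$, and replace $\sigma_u$ by the sampler $\sigma_u^{M_u,W}$ of Lemma \ref{l:round}.

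The new support of $\sigma_u$ lies in the old one, and $f_u$ equals $M_u$ on all of it. So the invariant is preserved. Conditioned on the past, the pair $(W,X^u)$ is an ordinary run of $\sigma_u$. Hence the expected increase of $\Phi(\sigma_u)$ is at most $30$ times the entropy of $M_u$, and so at most $30$ times its expected length.

By the invariant, the final board is always the transcript of some input, and thus has at most $C$ bits. Summing over bidders and rounds, the final samplers satisfy $\E\sum_u\Phi(\sigma_u)\le30C$. Fix an outcome with $\sum_u\Phi(\sigma_u)\le30C$.

To form $G^-$, give every bidder a demand set inside $T$, using Fact \ref{f:two}(i). Then $\nu(G^-)\le|T|\le(r+1)s$.

To form $G^+$, call an item of $[s]\times[d]$ \emph{possible} for $u$ if it lies in $S(x)$ for some $x\in\supp(\sigma_u)$. By Fact \ref{f:two}(ii), at most $270dC$ bidder--item pairs are impossible. A uniformly random injection of the $sd$ items into the $n$ bidders uses any given pair with probability $1/n$. So some injection uses at least
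\[
sd-270dC/n\ \ge\ n-s-270C/s
\]
possible pairs. For each bidder in such a pair, choose $x^u\in\supp(\sigma_u)$ so that $S(x^u)$ contains her item. For the other bidders choose any $x^u\in\supp(\sigma_u)$. The resulting graph $G^+$ has the required matching. By the invariant, $G^-$ and $G^+$ have the same transcript.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
If $\pi$ outputs a matching, append a round in which each bidder writes one bit, saying whether she received an item that she demands. The transcript now determines $|\hat M\cap E(G)|$, which is an estimate of the welfare within the approximation ratio of $\pi$. If $\pi$ finds a perfect matching whenever one exists, this number also decides whether one exists. So it suffices to treat estimation and decision, for protocols with $r+1$ rounds and cost $3n\ell r$.

Let $s=3240\,\ell r$. If $s>n/4$, the claimed bound on $\alpha$ is below $1$. Otherwise Theorem \ref{t:fool} gives graphs with the same transcript and
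\begin{equation}\label{e:gap}
\nu(G^-)\le(r+2)s\le9720\,\ell r^2,\qquad\nu(G^+)\ge n/2 .
\end{equation}
Their common estimate lies between $\nu(G^+)/\alpha$ and $\nu(G^-)$. Hence $\alpha\ge n/(19440\,\ell r^2)$.

For perfect matchings, let $n'=\lfloor2n/3\rfloor$. Extend a graph $G$ with $n'$ vertices on each side by $n-n'$ bidders and $n-n'$ items, each adjacent to the whole opposite side. The extended graph has a perfect matching exactly when $\nu(G)\ge2n'-n$, and this threshold lies between $n/3-2$ and $n'/2$. The messages of the added bidders can be computed from the board, so $\pi$ yields a protocol for $G$. If $\ell r^2\le cn$ for a small enough absolute constant $c$, then \eqref{e:gap} with $n'$ in place of $n$ gives graphs on opposite sides of the threshold with the same transcript. This is a contradiction.
\end{proof}

\begin{remark}\upshape
The same proof gives two further bounds.
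\begin{enumerate}[(i)]
\item A deterministic $r$-round protocol of cost $C\ge n$ has ratio $\Omega(n^2/(rC))$, however its bits are divided among bidders and rounds. To see this, take $s$ to be a large multiple of $\lceil C/n\rceil$.
\item A protocol that uses $b$ random bits in total has ratio $\Omega(n/(2^b\ell r^2))$. To see this, run it on all $2^b$ seeds in parallel, check all the outputs in one more round, and keep the best.
\end{enumerate}
\end{remark}

\section{The upper bound}

\begin{theorem}\label{t:upper}
Let $\ell\ge\log n$ and $1\le k\le n$. There is a deterministic protocol with bandwidth $\ell$ and $O(\sqrt{k/\ell}+\log^2n)$ rounds that outputs a matching of $G$ of size at least $\min\{k,\nu(G)/4\}$.
\end{theorem}

A bidder can name only about $\ell/\log n$ items in a round. To avoid losing this logarithm, our bidders name one item at a time, and spend the rest of their bandwidth on ruling out groups of items at one bit per group.

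We may assume that $n$ is large and that $\ell\le n$. Let $s=\lceil\sqrt{k\ell}\,\rceil\le n$, and put
\[
R_0=\frac{2s}{\ell}+\frac{1536\,k}{s}+(1792\log n+1)(\log n+1),\qquad R=\lceil R_0+3\log n\rceil .
\]
Then $R=O(\sqrt{k/\ell}+\log^2n)$ and $R\le n$.

Each bidder $u$ has a fixed public map $b_u$ from the items to $s$ \emph{bins}. The protocol grows a matching $\hat M$. A bin of $u$ is \emph{live} if it contains an unmatched item that she demands. The board records a list $L_u$ that contains all her live bins, initially $L_u=[s]$. She is \emph{active} while she is unmatched and $L_u\ne\emptyset$.

The protocol has $R$ steps. At the start of a step, a public rule splits each nonempty list into groups of fewer than $2g$ bins, where $g=\lceil4\log n\rceil$. Each active bidder then does one of two things, and announces which.

\begin{itemize}
\item {\bf Update.} If she has an unfinished update, she continues it. Otherwise, if at most half of $L_u$ is live, she starts one. An update transmits, at $\ell$ bits per step, the $|L_u|$-bit indicator of the bins that were live when it started. When it ends, these bins become the new $L_u$.
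\item {\bf Propose.} In the remaining case, more than half of some group is live. She names such a group and the set $B_u$ of its live bins. After these sets are on the board, a public rule selects one bin from each $B_u$. She then names an unmatched item in her selected bin that she demands.
\end{itemize}

Let $N_j$ be the set of items named in step $j$. Each of them is matched to one of the bidders who named it, so the sets $N_j$ are disjoint and $\sum_j|N_j|=|\hat M|$. A bin that stops being live never becomes live again, so the lists remain valid. A step takes two exchanges of $O(\ell+\log n)$ bits per bidder, which fit in $O(1)$ rounds.

It remains to choose the public rules and the maps $b_u$. Call a set $N$ of items \emph{sparse} for $u$ if $|b_u(N)\cap L_u|\le|L_u|/256$.

\begin{claim}\label{c:sparse}
The two public rules can be chosen, as functions of the board, so that in every step $j$ the set $N_j$ is sparse for at most $3|N_j|\log n$ proposers.
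\end{claim}

\begin{proof}
A list of fewer than $2g$ bins forms a single group. Split every other list at random, independently, into groups of prescribed sizes in $[g,2g)$. Call $u$ \emph{unlucky} for $N$ if $N$ is sparse for her but $b_u(N)$ contains at least a quarter of one of her groups. This cannot happen with a single group. For a random group of size $t\ge g$ it has probability at most $2^t\cdot256^{-t/4}\le n^{-4}$. So $u$ is unlucky for a fixed $N$ with probability at most $n^{-3}$. The probability that some nonempty $N$ has at least $|N|$ unlucky bidders is then at most $\sum_{t=1}^nn^t\cdot n^t\cdot n^{-3t}<1$. The first rule takes groups for which no such $N$ exists.

Now fix the proposers and their sets $B_u$. Let $P(N)$ be the set of proposers for whom $N$ is sparse and who are not unlucky for $N$. For $u\in P(N)$, at most half of $B_u$ lies in $b_u(N)$. Select the bins uniformly and independently. If $|P(N)|\ge2|N|\log n$, then with probability at most $n^{-2|N|}$ every selected bin contains an item of $N$. Since $\sum_{t=1}^nn^t\cdot n^{-2t}<1$, some selection avoids this event for all such nonempty $N$. The second rule takes that selection.

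If there is a proposer, then $N_j$ is nonempty and has an item in every selected bin. Hence $|P(N_j)|<2|N_j|\log n$. Adding the fewer than $|N_j|$ unlucky bidders proves the claim.
\end{proof}

For disjoint sets $N_1,\dots,N_R$ and an interval $J\subseteq[R]$, let $N_J=\bigcup_{j\in J}N_j$. Call $u$ \emph{overloaded} if, for some interval $J$, one of her bins contains more than $6|N_J|/s+7\log n$ items of $N_J$.

\begin{claim}\label{c:load}
There are maps $b_u$ such that, for all disjoint $N_1,\dots,N_R$, at most $\sum_j|N_j|$ bidders are overloaded.
\end{claim}

\begin{proof}
Choose all values of all the maps uniformly and independently. By the Chernoff bound, a binomial variable exceeds $y$ with probability at most $2^{-y}$ whenever $y$ is at least six times its mean. So, for a fixed sequence, each bidder is overloaded with probability at most $R^2s\,n^{-7}\le n^{-4}$. There are at most $(nR)^t\le n^{2t}$ sequences of total size $t$, and at most $n^t$ sets of $t$ bidders. Nobody is overloaded when $t=0$. The claim therefore fails with probability at most $\sum_{t=1}^nn^{3t}\cdot n^{-4t}<1$.
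\end{proof}

\begin{proof}[Proof of Theorem \ref{t:upper}]
Suppose that $|\hat M|<k$ at the end. Consider a bidder $u$ who is still active and is not overloaded. Every completed update at least halves her list, so she uses at most $\log n+1$ lists, of total size at most $2s$. Hence she spends at most $2s/\ell+\log n+1$ steps on updates.

Let $J$ be the interval of steps in which her list is $L$. Then
\[
\sum_{j\in J}|b_u(N_j)\cap L|\le|L|\,\bigl(6|N_J|/s+7\log n\bigr).
\]
So $N_j$ fails to be sparse for her in at most $1536|N_J|/s+1792\log n$ of these steps. Summing over her lists, there are at most $R_0$ steps in which she updates or $N_j$ is not sparse for her. In each of the remaining steps, at least $3\log n$ in number, she is a proposer for whom $N_j$ is sparse.

By Claim \ref{c:sparse}, there are at most $3|\hat M|\log n$ such bidder--step pairs in all. So at most $|\hat M|$ bidders are active at the end without being overloaded. By Claim \ref{c:load}, at most $2|\hat M|$ bidders are active at the end.

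An unmatched inactive bidder has an empty list, so all the items she demands are matched. The endpoints of $\hat M$ and the active bidders therefore form a vertex cover of $G$, and $\nu(G)\le4|\hat M|$.
\end{proof}

\begin{corollary}
Fix $\eps>0$. For $\alpha\ge1+\eps$ and $\ell\ge\log n$, the least number of rounds in which a deterministic protocol with bandwidth $\ell$ achieves ratio $\alpha$ is $\Omega(\sqrt{n/(\alpha\ell)})$ and $O(\sqrt{n/(\alpha\ell)}+\log^3n)$. In particular, it is $\Theta(\sqrt{n/(\alpha\ell)})$ whenever $\alpha\ell\le n/\log^6n$.
\end{corollary}

\begin{proof}
The lower bound is Theorem \ref{t:main}. For $\alpha\ge4$, apply Theorem \ref{t:upper} with $k=\lceil n/\alpha\rceil$.

For $\alpha<4$ we first compute a maximal matching. For $i=0,1,\dots$, apply Theorem \ref{t:upper} with $k=\lceil(3/4)^in\rceil$ to the graph induced on the unmatched vertices. Deleting the vertices of a matching of size $t$ lowers the maximum matching size by at least $t$. By induction, the remaining graph has maximum matching size at most $(3/4)^in$ before iteration $i$. After $O(\log n)$ iterations it has no edges, and we have used $O(\sqrt{n/\ell}+\log^3n)$ rounds.

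Assadi, Liu and Tarjan \cite{ALT21} obtain a $(1+\eps)$-approximation from $O(\eps^{-2})$ successive maximal matchings. Each is computed in the subgraph that joins every currently unassigned bidder to her cheapest demanded items of price below $1$. The prices and the assignment are determined by the earlier matchings. These matchings are on the board, so every bidder knows her edges in each subgraph, and the protocol above applies to it.
\end{proof}

\end{document}
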